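\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{letteredthm}{Theorem}
\renewcommand{\theletteredthm}{\Alph{letteredthm}}
\newtheorem{letteredcor}[letteredthm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{thm*}{Theorem}

\def\bC{{\mathbb C}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\cC{{\mathcal C}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\Ham{{\mathrm{Ham}}}
\def\ent{{\mathrm{ent}}}
\def\drift{{\mathrm{drift}}}
\def\len{{\mathrm{length}}}
\def\id{{\mathrm{id}}}
\def\dbar{{\bar d}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Entropy and Hofer's metric on the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $R>0$ the Hamiltonian group of the two-sphere contains a Hofer ball of radius $R$ on which the topological entropy is at least $R$. Chor and Meiwes proved this for surfaces of genus at least two. We also classify the smooth area-preserving maps of the sphere of zero entropy up to sublinear Hofer error in their iterates: they are limits of integrable twist maps, and link spectral invariants tell them apart. Both proofs bound Hofer distance by the area displaced during a deformation, of a curve in the first case and of the area form in the second.
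\end{abstract}

\maketitle

\section{Introduction.}

The \emph{Hofer norm} $\|\varphi\|$ of a Hamiltonian diffeomorphism of a surface $\Sigma$ is the infimum of $\int_0^1 \osc H_t \, dt$ over the Hamiltonians that generate it, where $\osc = \max - \min$. It gives a bi-invariant metric $d$ on the group $\Ham(\Sigma)$. This metric ignores the derivatives of the Hamiltonian, and one may ask how much of the dynamics it remembers. In particular, can a map be so chaotic that no perturbation of a given Hofer size, however large, destroys its topological entropy $\ent(\varphi)$?

Alves and Meiwes proved that entropy is lower semicontinuous for $d$, so that it survives small perturbations \cite{AM}. Large perturbations were treated on surfaces of positive genus by Khanevsky \cite{Kh21}, and by Chor and Meiwes, whose work implies the following.

\begin{thm*}[Chor--Meiwes \cite{CM}]
If $\Sigma$ is closed and has genus at least two, then for every $R>0$ there is a ball of radius $R$ in $\Ham(\Sigma)$ on which $\ent \geq R$.
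\end{thm*}

\noindent
These arguments rely on non-contractible curves and orbits, and to our knowledge the question has remained open for the sphere. We answer it here. Throughout, $S^2$ is the round unit sphere, $\omega$ is its area form rescaled to have total area $1$, and diffeomorphisms are $C^\infty$.

\begin{letteredthm}\label{thm:balls}
There exist $f \in \Ham(S^2)$ and $c>0$ such that
\[ \ent(\varphi) \geq ck - d(\varphi,f^k) \]
for all $\varphi \in \Ham(S^2)$ and $k \geq 1$. In particular, for every $R>0$ there is a ball of radius $R$ in $\Ham(S^2)$ on which $\ent \geq R$.
\end{letteredthm}

\noindent
On a surface with boundary we take Hamiltonians to be supported in the interior.

\begin{letteredcor}\label{cor:planar}
Such balls also exist for the disc, the annulus, and every other compact connected surface of genus zero.
\end{letteredcor}

Thus the maps of zero entropy are far from filling out $\Ham(S^2)$, and our second theorem says where they lie. Let $z \colon S^2 \to [0,1]$ be the height function, normalized so that $\{z \leq a\}$ has area $a$. Let $\theta \in \bR/\bZ$ be the longitude, so that $\omega = dz \wedge d\theta$. For $h \in C^\infty[0,1]$, the Hamiltonian $h \circ z$ generates the integrable twist map
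\[ \tau_h(z,\theta) = (z, \theta + h'(z)). \]

We compare other maps with these by means of the link spectral invariants of Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini, and Smith \cite{CGHMSS}, which built on \cite{PS23}. Call a pair $(k,\lambda)$ \emph{admissible} if it is $(1,1/2)$, or if $k \geq 2$ and $1/(k+1) \leq \lambda < 1/2$. Its \emph{levels} are the $k$ equally spaced numbers $\lambda = t_1, \dots, t_k = 1-\lambda$. The product of the circles $\{z = t_j\}$ is a Lagrangian torus in the $k$th symmetric product of the sphere. We need just three properties of its homogenized spectral invariant.

\begin{thm}[Properties of link spectral invariants \cite{CGHMSS}]\label{thm:link}
For each admissible pair there is a function $\mu_{k,\lambda} \colon \Ham(S^2) \to \bR$ satisfying the following:
\begin{enumerate}
\item \emph{Homogeneity.} $\mu_{k,\lambda}(\varphi^n) = n \mu_{k,\lambda}(\varphi)$.
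\item \emph{Lipschitz bound.} $|\mu_{k,\lambda}(\varphi) - \mu_{k,\lambda}(\psi)| \leq d(\varphi,\psi)$.
\item \emph{Lagrangian control.} $\mu_{k,\lambda}(\tau_h) = \frac1k \sum_j h(t_j) - \int_0^1 h$.
\end{enumerate}
\end{thm}

\begin{letteredthm}\label{thm:zero}
Suppose that $\varphi \in \Ham(S^2)$ has zero topological entropy.
\begin{enumerate}
\item For every $\epsilon>0$ there is an $h \in C^\infty[0,1]$ such that $d(\varphi^n,\tau_h^n) \leq \epsilon n$ for all large $n$.
\item There is a unique continuous $h_\varphi \colon (0,1) \to \bR$ such that $h_\varphi(1-t) = h_\varphi(t)$ and $\mu_{k,\lambda}(\varphi) = \frac1k \sum_j h_\varphi(t_j)$ for all admissible pairs.
\item If $\psi$ also has zero entropy, then $d(\varphi^n,\psi^n) = o(n)$ if and only if $h_\varphi = h_\psi$.
\end{enumerate}
\end{letteredthm}

Katok asked whether low-dimensional conservative systems of zero entropy are limits of integrable ones (see \cite{BH}). Theorem~\ref{thm:zero} does not answer that question as posed, but it does answer its counterpart in the asymptotic Hofer geometry of the sphere. The closest earlier result is that of Buhovsky, Feuerstein, Polterovich, and Shelukhin, who reduce the Hofer growth of an \emph{autonomous} flow on the sphere to that of a function of the height \cite{BFPS}. They work with the level curves of the Hamiltonian. A map of zero entropy may be ergodic \cite{AK}, in which case there are no such curves to work with.

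Our method has a parallel in Greene and Lobb's work on the square peg problem \cite{GL}. They estimate the spectral invariants of a Jordan curve by deforming the curve to a simple model. Moser's method makes an area-preserving deformation Hamiltonian, and both the Hofer length of the deformation and the change in the action are controlled by the area that it displaces. We use estimates of this kind twice.

The first use concerns \emph{equators}, the smooth Jordan curves that bisect the area of $S^2$. Their Hofer distance is $d(L,L') = \inf\{\|\varphi\| : \varphi(L) = L'\}$.

\begin{defin}\label{defin:drift}
The \emph{drift} of $\varphi \in \Ham(S^2)$ is $\drift(\varphi) = \lim_{n} d(L,\varphi^n(L))/n$, where $L$ is any equator.
\end{defin}

\noindent
The group acts on equators by isometries, so the limit exists and does not depend on $L$. The following recent theorem solved the long-standing equator problem; see \cite{ST,JW} for earlier progress.

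\begin{thm}[{Polterovich--Shelukhin \cite[Theorem 1.1]{PS26}}]\label{thm:PS}
There exist $f \in \Ham(S^2)$ and an equator $L$ for which $d(L,f^n(L))$ grows linearly in $n$. That is, $\drift(f)>0$.
\end{thm}

\noindent
This supplies the map $f$ of Theorem~\ref{thm:balls}; it plays no role in Theorem~\ref{thm:zero}. Humili\`ere showed that autonomous maps have zero drift (see \cite{ST}). We bound the drift of an arbitrary map.

\begin{prop}\label{prop:log}
If two equators meet transversely in $n$ points, then their Hofer distance is at most $\log n$. Consequently $\drift(\varphi) \leq \ent(\varphi)$ for every $\varphi \in \Ham(S^2)$.
\end{prop}

\noindent
Khanevsky proved a bound linear in $n$ for diameters of the disc \cite{Kh09}. The logarithm is modeled on Hempel's bound in the curve complex \cite{Hem}. The additional difficulty here is that every surgery has to bisect the area exactly.

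In the second use we deform the area form. We follow $m$ random points under $\varphi^n$ and move all of the area into small discs around them. The Hofer cost of doing so is the resulting change in the action, which is $O(m^{-1/8} n)$. What remains of $\varphi^n$ is a braid, and zero entropy makes this braid a product of $o(n)$ powers of Dehn twists. Braids of random orbits were introduced into the subject by Gambaudo and Ghys \cite{GG04}. Brandenbursky and Marcinkowski combined them with Yomdin's theorem to construct quasimorphisms that vanish on maps of zero entropy \cite{BM}. We borrow that combination. The new step is to recover the map from its braid in Hofer's metric.

Entropy enters both proofs only through the following result.

\begin{thm}[Yomdin \cite{Yom}]\label{thm:yomdin}
If $\varphi$ is a $C^\infty$ diffeomorphism of $S^2$ and $\gamma$ is a smooth closed curve, then $\limsup_n \frac1n \log \len(\varphi^n(\gamma)) \leq \ent(\varphi)$.
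\end{thm}

\subsection*{Plan of the paper.}
Section~\ref{sec:equators} treats equators and proves Theorem~\ref{thm:balls} and Corollary~\ref{cor:planar}. Section~\ref{sec:area} estimates the cost of deforming the area form and applies the estimate to maps that fix finitely many small discs. Section~\ref{sec:zero} specializes to zero entropy and proves Theorem~\ref{thm:zero}.

\section{Equators and the proof of Theorem~\ref{thm:balls}.}\label{sec:equators}

In Subsection~\ref{subsec:surgery} we find a move of bounded cost that removes a quarter of the intersections between two equators. In Subsection~\ref{subsec:drift} we iterate it.

\subsection{Surgery.}\label{subsec:surgery}

\begin{lem}\label{lem:two}
If two equators meet transversely in exactly two points, then their Hofer distance is at most $1/4$.
\end{lem}

\begin{proof}
The four complementary lunes have areas $a$, $1/2-a$, $a$, $1/2-a$, where we may take $a \leq 1/4$. Choose an orientation-preserving diffeomorphism that carries the equators to two great circles through the poles, and carries each lune to a lune of the same area. It pushes $\omega$ forward to a form $\omega + d\alpha$.

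By Stokes's theorem, $\alpha$ has the same integral along each of the four meridians. After subtracting an exact form, we may therefore assume that $\alpha$ pulls back to zero on both great circles. Moser's vector field for the path $\omega + s\,d\alpha$ is then tangent to both circles, so the diffeomorphism may be taken to preserve $\omega$. One great circle is carried to the other by the rotation generated by $\pm az$, whose norm is at most $a$.
\end{proof}

\begin{lem}\label{lem:surgery}
Suppose that equators $L$ and $L'$ meet transversely in $n \geq 4$ points. Then there is an equator $L''$, transverse to both, with $|L'' \cap L'| = 2$ and $|L'' \cap L| \leq 3n/4$.
\end{lem}

\begin{proof}
Let $D_+$ and $D_-$ be the closed discs bounded by $L'$. The curve $L$ meets each of them in $n/2$ disjoint \emph{chords}, which cut it into \emph{faces}. Each face $\Phi$ is a disc that meets $L'$ in one or more arcs. Choose a measure $\nu_\Phi$ on these arcs, of positive density, whose total mass is the area of $\Phi$. Summing over the faces of both discs gives a probability measure $\nu$ on $L'$. We use it to identify $L'$ with $\bR/\bZ$.

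Take $p \in L'$ and $q = p + 1/2$, with neither point on $L$. In each of $D_\pm$, draw an arc from $p$ to $q$ that crosses once each chord separating $p$ from $q$ and misses the other chords. We choose the arcs so that their union is a smooth Jordan curve $L''$ transverse to $L$ and $L'$. Let $D''$ be the disc that is bounded by $L''$ and contains the interval $[p,q] \subset L'$.

We claim that the arcs can be drawn so that $\Phi \cap D''$ has area $\nu_\Phi([p,q])$ for every face $\Phi$. This is automatic if $L''$ misses $\Phi$. Otherwise $L''$ cuts $\Phi$ into two pieces along a single arc, and each piece contains an interval of $L'$. Hence $\nu_\Phi([p,q])$ lies strictly between $0$ and the area of $\Phi$, and we can achieve this value by moving the arc inside $\Phi$, away from its ends. This proves the claim. Now $D''$ has area $\nu([p,q]) = 1/2$, so $L''$ is an equator.

It remains to choose $p$ so that at most $n/4$ chords of $D_+$ separate $p$ from $q$, for then $|L'' \cap L| \leq n/4 + n/2$. To each chord of $D_+$ assign a closed interval of $\bR/\bZ$ with the same endpoints and of length at most $1/2$. A chord can separate $p$ from $q$ only if its interval contains one of them. Two of these intervals have four distinct, unlinked endpoints, and they are too short to cover the circle. Hence they are nested or disjoint.

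Among the maximal intervals, let $J$ be one that contains the largest number of intervals. Every other maximal interval contains at most $n/4$ of them. Write $J = [0,l]$ and take $p = -\epsilon$ for a small $\epsilon>0$, so that $p$ lies in no interval. If $l<1/2$, then $q \notin J$, and so $q$ lies in at most $n/4$ intervals. If $l = 1/2$, then $J$ is the only interval containing $q$, and $1 \leq n/4$.
\end{proof}

\subsection{Drift and entropy.}\label{subsec:drift}

\begin{proof}[Proof of Proposition~\ref{prop:log}]
Two equators cannot be disjoint, so $n$ is even and positive. We induct on $n$. If $n = 2$, then Lemma~\ref{lem:two} gives $d(L,L') \leq 1/4 < \log 2$. If $n \geq 4$, then Lemmas~\ref{lem:two} and~\ref{lem:surgery} give
\[ d(L,L') \leq d(L,L'') + \tfrac14 \leq \log n - \log\tfrac43 + \tfrac14 < \log n. \]

Now let $L_0$ be a great circle and $L$ any equator. By Crofton's formula, a random great circle meets $L$ in $\len(L)/\pi$ points on average, and almost every great circle is transverse to $L$. Any great circle is within $1/4$ of $L_0$. Therefore
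\[ d(L_0,L) \leq \tfrac14 + \log(\len(L)/\pi) \leq \log \len(L). \]
Put $L = \varphi^n(L_0)$ and apply Theorem~\ref{thm:yomdin}.
\end{proof}

The logarithm is optimal up to a constant factor. Indeed, for $f$ as in Theorem~\ref{thm:PS}, the length of $f^n(L_0)$ grows at most exponentially, while its distance from every great circle grows linearly.

\begin{proof}[Proof of Theorem~\ref{thm:balls}]
Take $f$ from Theorem~\ref{thm:PS} and set $c = \drift(f)$. Bi-invariance gives
\[ d(\varphi^n(L), f^{kn}(L)) \leq d(\varphi^n,f^{kn}) \leq n\, d(\varphi,f^k). \]
Hence $\ent(\varphi) \geq \drift(\varphi) \geq \drift(f^k) - d(\varphi,f^k) = ck - d(\varphi,f^k)$. For the last assertion, center the ball at $f^k$ with $ck \geq 2R$.
\end{proof}

We use the next observation here and again in Section~\ref{sec:zero}.

\begin{lem}\label{lem:fixed}
Every $\varphi \in \Ham(S^2)$ is generated by a $1$-periodic Hamiltonian $H_t$ that vanishes, together with its differential, at some point $p$ independent of $t$.
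\end{lem}

\begin{proof}
Take a fixed point $p$ of $\varphi$ and a Hamiltonian isotopy $\varphi_t$ from $\id$ to $\varphi$. The fibers of $SO(3) \to S^2$ are connected, so the loop $\varphi_t(p)$ has the form $A_t(p)$ for a loop of rotations $A_t$ based at $\id$. The isotopy $A_t^{-1}\varphi_t$ fixes $p$. Reparametrize it to be stationary near its ends, and normalize its Hamiltonian to vanish at $p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:planar}]
Apply Lemma~\ref{lem:fixed} to $f$, and cut the Hamiltonian off so that it vanishes on a small disc $U$ about $p$. If the cutoff takes place close enough to $p$, then the new map $g$ satisfies $d(f,g) \leq c/2$. It follows that $\ent(\varphi) \geq ck/2 - d(\varphi,g^k)$ for all $\varphi$ and $k$.

Let $\Sigma$ have genus zero and non-empty boundary. Rescaling its area form only rescales Hofer's metric, so we may identify $\Sigma$ with the complement in $S^2$ of finitely many small discs in $U$. Then $g \in \Ham(\Sigma)$. Extension by the identity from $\Sigma$ to $S^2$ preserves entropy and does not increase distances, so the last inequality holds in $\Ham(\Sigma)$ as well.
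\end{proof}

\section{Deformations of the area form.}\label{sec:area}

In Subsection~\ref{subsec:moser} we show that changing the area form moves a map, in Hofer's metric, by no more than the change in its action. In Subsection~\ref{subsec:winding} we bound that change using winding numbers. In Subsection~\ref{subsec:discs} we concentrate the area in finitely many discs.

We shall often use two consequences of bi-invariance:
\begin{equation}\label{eq:biinv}
d(\varphi\psi,\varphi'\psi') \leq d(\varphi,\varphi') + d(\psi,\psi'), \qquad d(\varphi, g\varphi g^{-1}) \leq 2\|g\|.
\end{equation}

\subsection{Moser's method and the action.}\label{subsec:moser}
Let $\sigma$ be a smooth non-negative $2$-form on $S^2$ of integral $1$. For $0 \leq s < 1$, the form $\omega_s = (1-s)\omega + s\sigma$ is an area form. Given a primitive $\alpha$ of $\sigma - \omega$, define a vector field $Y_s$ by $\omega_s(Y_s,\cdot) = -\alpha$, and write $I^\alpha_s$ for its flow. Cartan's formula gives $(I^\alpha_s)^*\omega_s = \omega$.

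If $\Psi$ preserves both $\omega$ and $\sigma$, we set
\[ \Psi_s = (I_s^\alpha)^{-1} \circ \Psi \circ I_s^\alpha \in \Ham(S^2). \]
The assignment $\Psi \mapsto \Psi_s$ is a homomorphism. The form $\Psi^*\alpha - \alpha$ is closed, so it equals $dF$ for some function $F$. We call $F$ the \emph{action difference} of $\Psi$. It is defined up to a constant.

\begin{lem}\label{lem:moser}
For all $0 \leq s < 1$ we have the following:
\begin{enumerate}
\item $\|(I^\alpha_s)^{-1} \circ I^{\alpha + du}_s\| \leq \osc u$ for every smooth function $u$;
\item $d(\Psi,\Psi_s) \leq \osc F$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y'_s$ be the vector field associated to $\alpha + du$. The path $(I^\alpha_s)^{-1} \circ I^{\alpha+du}_s$ starts at $\id$ and is generated by $(I^\alpha_s)^*(Y'_s - Y_s)$. The contraction of this field with $\omega = (I^\alpha_s)^*\omega_s$ is $-d(u \circ I_s^\alpha)$. So the path has a Hamiltonian of oscillation $\osc u$, which proves (1).

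Since $\Psi$ preserves each $\omega_s$, the flow associated to $\Psi^*\alpha = \alpha + dF$ is $\Psi^{-1} \circ I^\alpha_s \circ \Psi$. Taking $u = F$ in (1) gives $\|\Psi_s^{-1}\Psi\| \leq \osc F$.
\end{proof}

\subsection{Winding numbers.}\label{subsec:winding}
Pick a point $\infty \in S^2$, not necessarily a pole of $z$, and identify its complement with $\bC$ by stereographic projection. Then $\omega$ has density $\pi^{-1}(1+|x|^2)^{-2}$. For $x \in \bC$, let $\vartheta_x$ be the $1$-form $\frac{1}{2\pi} d_y \arg(y-x)$. From now on we use the primitive
\[ \alpha = \int_{\bC} \vartheta_x \, (\sigma-\omega)(x). \]
It is the conjugate differential of the logarithmic potential of $\sigma - \omega$. Since $\sigma-\omega$ is smooth and has integral zero, this potential is smooth on all of $S^2$, and $d\alpha = \sigma-\omega$.

For a probability measure $\nu$ on $\bC$, set
\[ \delta(\nu) = \sup\Big\{ \Big|\int g \, d(\nu - \omega)\Big| : |g| \leq 1 \text{ and } g \text{ is $1$-Lipschitz on } \bC \Big\} \leq 2. \]
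The proof of the next lemma expresses the action as an average winding number, following Fathi and Gambaudo--Ghys \cite{GG97}.

\begin{lem}\label{lem:winding}
Let $\psi_t$, for $0 \leq t \leq T$, be a Hamiltonian isotopy that fixes $\infty$ and whose generating vector fields $V_t \colon \bC \to \bC$ are $\Lambda$-Lipschitz. If $\psi_T$ preserves $\sigma$, then its action difference satisfies
\[ \osc F \leq 2\Lambda \int_0^T \delta\big((\psi_t)_*\sigma\big)^{2/3} \, dt. \]
\end{lem}

\begin{proof}
For $x \neq y$, the number of turns made by $\psi_t(y) - \psi_t(x)$ is
\[ W(x,y) = \frac{1}{2\pi}\int_0^T K_t(\psi_t(x),\psi_t(y))\,dt, \quad \text{where} \quad K_t(x,y) = \im \frac{V_t(y) - V_t(x)}{y-x}. \]
We have $d_y W(x,y) = \psi_T^*\vartheta_{\psi_T(x)} - \vartheta_x$. Integrate this identity along a path in the variable $y$, and then against the $\psi_T$-invariant form $\sigma-\omega$ in the variable $x$. Fubini's theorem applies because $1/|y-x|$ is locally integrable. We find that we may take
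\[ F(y) = \int W(x,y)\,(\sigma-\omega)(x) = \frac{1}{2\pi}\int_0^T \!\! \int K_t(x,\psi_t(y))\,\big((\psi_t)_*\sigma - \omega\big)(x)\,dt. \]
It now suffices to show, for all $t$, all $y$, and every absolutely continuous probability measure $\nu$, that
\begin{equation}\label{eq:kernel}
\Big|\int K_t(\cdot,y)\,d(\nu-\omega)\Big| \leq 6\Lambda\,\delta(\nu)^{2/3}.
\end{equation}

Write $K = K_t(\cdot,y)/\Lambda$ and $\delta = \delta(\nu)$. Then $|K| \leq 1$ and $|\nabla K(x)| \leq 2/|x-y|$. For $0<\eta \leq 1$, let $\chi(x) = \min(1,|x-y|/\eta)$. The function $\chi K$ is $(3/\eta)$-Lipschitz, so it contributes at most $3\delta/\eta$ to $|\int K \, d(\nu-\omega)|$. The function $(1-\chi)K$ contributes at most
\[ \int (1-\chi)\,d(\nu+\omega) \leq \delta/\eta + 2\int(1-\chi)\,\omega \leq \delta/\eta + 2\eta^2. \]
If $0<\delta \leq 1$, then the choice $\eta = \delta^{1/3}$ gives \eqref{eq:kernel}. If $\delta = 0$ or $\delta>1$, then \eqref{eq:kernel} is immediate.
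\end{proof}

\subsection{Concentrating the area in discs.}\label{subsec:discs}
Fix a set $X = \{x_1,\dots,x_m\} \subset \bC$ of $m \geq 4$ points. Let $B_i(r)$ be the closed spherical disc of radius $r$ about $x_i$. For small $r$, let $S_r$ be the surface obtained by removing the interiors of these discs, and let $\Gamma$ be its mapping class group, with the boundary fixed pointwise. Radial shrinking identifies these groups for different $r$. We write $i(\cP,\cP')$ for the total geometric intersection number in $S^2 \setminus X$ of two finite sets of simple closed curves.

We use the fact that distance in the pants graph of $S_r$ is at most logarithmic in the intersection number. In the form that we need, it says that for each pants decomposition $P$ there are a finite set of curves $\cP \supset P$ and a constant $C$ such that
\begin{equation}\label{eq:pants}
d_{\mathrm{pants}}(P,\beta P) \leq C \log\big(2 + i(\cP,\beta\cP)\big) \quad \text{for all } \beta \in \Gamma.
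\end{equation}
Lackenby and Yazdi prove this with $\cP = P$ \cite{LY}. With $\cP$ a complete marking, it also follows from the distance formulas of Masur--Minsky \cite{MM} and Choi--Rafi \cite{CR}. Fix such $P$ and $\cP$, with smooth representatives.

\begin{lem}\label{lem:twists}
There are a finite set $\cC$ of non-contractible simple closed curves in $S_r$, possibly boundary parallel, and a constant $C$ such that every $\beta \in \Gamma$ is a product of at most $C\log(2+i(\cP,\beta\cP))$ powers of Dehn twists about curves in $\cC$.
\end{lem}

\begin{proof}
The group $\Gamma$ acts on the pants graph with finitely many orbits of vertices and of oriented edges. Choose representatives $P = P_1, \dots, P_q$ for the vertices. Choose representatives for the edges of the form $(P_a, \gamma P_b)$, and write each of the finitely many $\gamma \in \Gamma$ that occur as a product of Dehn twists. Let $\cC$ consist of the curves of these twists, the curves of the $P_a$, and the boundary curves.

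Distinct curves of $P_a$ partition $X$ differently. So an element of the stabilizer $\Gamma_a$ of $P_a$ preserves each curve and each pair of pants. Hence $\Gamma_a$ is the abelian group generated by the twists about the $m-3$ curves of $P_a$ and the $m$ boundary curves (see \cite[Chapter 3]{FM}).

Write a shortest path from $P$ to $\beta P$ as $\beta_0P_{a_0}, \dots, \beta_lP_{a_l}$, with $\beta_0 = 1$ and $a_0 = a_l = 1$. Each $\beta_j^{-1}\beta_{j+1}$ lies in one of the double cosets $\Gamma_{a_j}\gamma\,\Gamma_{a_{j+1}}$, and $\beta_l^{-1}\beta$ lies in $\Gamma_1$. Each of these $l+1$ elements is thus a product of boundedly many powers of twists about curves in $\cC$. Now apply \eqref{eq:pants}.
\end{proof}

Let $\cT_m$ be the group of twist maps $\tau_h$ for which $h$ is affine on $[0,\frac{1}{2m}]$ and on $[1-\frac{1}{2m},1]$. By \eqref{eq:biinv},
\begin{equation}\label{eq:subadd}
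d(\varphi\psi,\cT_m) \leq d(\varphi,\cT_m) + d(\psi,\cT_m).
\end{equation}

\begin{prop}\label{prop:discs}
There is a constant $C_X$ such that the following holds for all small $r$. Suppose that $\sigma$ has mass $1/m$ in each disc $B_i(r)$, and that $\Psi \in \Ham(S^2)$ is the identity near these discs. If $F$ is the action difference of $\Psi$, then
\[ d(\Psi,\cT_m) \leq \osc F + C_X \log\big(2+i(\cP,\Psi\cP)\big). \]
\end{prop}

\noindent
It is important that $C_X$ depends on neither $r$ nor $\sigma$.

\begin{proof}
\emph{Choosing the twists.} Each curve in $\cC$ bounds a disc containing $j$ points of $X$, where $0<j<m$. Isotope the curve in $S^2 \setminus X$ so that it avoids $\infty$ and so that this disc $D$ has area exactly $a = j/m$. Choose $g \in \Ham(S^2)$ that carries $\{z \leq a\}$ to $D$. Choose $0 < w < 1/(2m)$ so that the collar $A = g(\{|z-a| \leq w\})$ avoids $X \cup \{\infty\}$. We use $g$ to transport the coordinates $p = z-a$ and $\theta$ to $A$. Let $b \colon \bR \to [0,1]$ be a smooth function that equals $0$ for $p \leq -w/2$ and $1$ for $p \geq w/2$. Then
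\[ T(p,\theta) = (p,\theta+b(p)) \]
is a Dehn twist supported in $A$. All of these choices depend only on $X$. We take $r$ so small that the discs $B_i(2r)$ miss the finitely many collars. Each $T$ then preserves both $\omega$ and $\sigma$.

\emph{Deforming the twists.} We claim that there is a constant $C'$, depending only on $X$, such that
\begin{equation}\label{eq:onetwist}
d\big((T^k)_s,\cT_m\big) \leq C' \quad \text{for all } k \in \bZ \text{ and } 0 \leq s < 1.
\end{equation}
On $A$ we have $d\alpha = -\omega$, so $\alpha + p\,d\theta$ is closed there. Its period along $\partial D$ is $\int_D(\sigma-\omega)$, which vanishes by our choice of $a$. Hence there is a smooth function $u$ on $S^2$ such that $\alpha' = \alpha + du$ equals $-p\,d\theta$ on $A$. The support of $\sigma$ stays a definite distance from $A$, so the formula defining $\alpha$ bounds it on $A$ independently of $r$ and $\sigma$. We can therefore choose $u$ with $\osc u$ bounded in terms of $X$.

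On $A$, the vector field associated to $\alpha'$ is $\frac{p}{1-s}\partial_p$. Thus $I^{\alpha'}_s$ carries $\{|p| \leq (1-s)w\}$ onto $A$ by the map $(p,\theta) \mapsto (p/(1-s),\theta)$. It follows that
\[ (I_s^{\alpha'})^{-1} \circ T^k \circ I_s^{\alpha'} = g\tau_hg^{-1}, \quad \text{where} \quad h'(z) = k\,b\Big(\frac{z-a}{1-s}\Big). \]
Note that $\tau_h \in \cT_m$. Setting $\kappa = (I_s^\alpha)^{-1} \circ I_s^{\alpha'}$, we get $(T^k)_s = (\kappa g)\tau_h(\kappa g)^{-1}$. By \eqref{eq:biinv} and Lemma~\ref{lem:moser}(1), this map is within $2\osc u + 2\|g\|$ of $\tau_h$. This proves \eqref{eq:onetwist}.

\emph{Deforming the remainder.} By Lemma~\ref{lem:twists}, we can write
\[ \Psi = T_1^{k_1}\cdots T_l^{k_l}\,Q, \qquad l \leq C\log\big(2+i(\cP,\Psi\cP)\big), \]
where the $T_j$ are among the chosen twists and $Q$ is isotopic to $\id$ with support in the interior of $S_r$. The map $Q$ preserves $\omega$ and $S_r$ is connected, so by Moser's method the isotopy may be taken to preserve $\omega$. It is then generated by some Hamiltonian $G_t$ on $S^2$. Its vector field vanishes on the support of $\sigma$, so with respect to $\omega_s$ the same isotopy is generated by $(1-s)G_t$. Therefore
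\[ \|Q_s\| \leq (1-s)\int_0^1\osc G_t\,dt. \]
Lemma~\ref{lem:moser}(2), together with \eqref{eq:subadd} and \eqref{eq:onetwist}, gives $d(\Psi,\cT_m) \leq \osc F + lC' + \|Q_s\|$. Let $s$ tend to $1$.
\end{proof}

\section{Zero entropy and the proof of Theorem~\ref{thm:zero}.}\label{sec:zero}

By \eqref{eq:biinv}, the sequence $d(\varphi^n,\psi^n)$ is subadditive. So
\[ \dbar(\varphi,\psi) = \lim_{n} \frac{d(\varphi^n,\psi^n)}{n} = \inf_{n} \frac{d(\varphi^n,\psi^n)}{n} \]
defines a pseudometric on $\Ham(S^2)$. Parts (1) and (2) of Theorem~\ref{thm:link} show that each $\mu_{k,\lambda}$ is $1$-Lipschitz for $\dbar$. We first deduce Theorem~\ref{thm:zero} from the following quantitative statement, and then we prove that statement.

\begin{prop}\label{prop:approx}
If $\ent(\varphi) = 0$, then there is a constant $C_\varphi$ such that for every $m \geq 4$ there exists $\tau_h \in \cT_m$ with $\dbar(\varphi,\tau_h) \leq C_\varphi m^{-1/8}$.
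\end{prop}

\subsection{Spectral invariants of the limit.}
For $h \in C^\infty[0,1]$, write
\[ h^\sharp(t) = \frac{h(t)+h(1-t)}{2} - \int_0^1 h \qquad \text{and} \qquad |h|_* = \dbar(\tau_h,\id). \]
Since $h \mapsto \tau_h$ is a homomorphism, $|\cdot|_*$ is subadditive and $\dbar(\tau_{h_1},\tau_{h_2}) = |h_1-h_2|_*$. The next lemma is an instance of Sikorav's trick \cite{Sik}; compare \cite{BFPS}.

\begin{lem}\label{lem:sikorav}
We have $|h|_* = |h^\sharp|_*$. If $h$ is supported in $[0,a]$ or in $[1-a,1]$, then $|h|_* \leq 4a\max|h|$.
\end{lem}

\begin{proof}
Write $\tau_h^n = \tau_{h/2}^n\tau_{h/2}^n$, and conjugate the second factor by a rotation that exchanges the poles. The result is $\tau_{h^\sharp}^n$. By \eqref{eq:biinv}, we have moved a distance bounded independently of $n$, which proves the first claim.

The second claim is clear if $a \geq 1/2$. Otherwise let $M = \lceil 1/(2a) \rceil$. Since $Ma<1$, there are $g_1,\dots,g_M \in \Ham(S^2)$ that carry the relevant polar cap of area $a$ to disjoint discs. The map $\tau_h^n$ is within $2\sum_j\|g_j\|$ of $\prod_j g_j\tau^n_{h/M}g_j^{-1}$. The factors of this product have disjointly supported Hamiltonians, so its norm is at most $2n\max|h|/M$.
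\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}, assuming Proposition~\ref{prop:approx}]
Part (1) is immediate.

For (2), we isolate a single level. Given $0<\lambda<1/2$, let $k = \lceil 1/\lambda \rceil \geq 3$ and $\lambda' = \lambda + \frac{1-2\lambda}{k-1}$. Both $(k,\lambda)$ and $(k-2,\lambda')$ are admissible, and the levels of the second pair are those of the first with $\lambda$ and $1-\lambda$ removed. Define
\[ \zeta_\lambda = \zeta_{1-\lambda} = \tfrac12\big(k\,\mu_{k,\lambda} - (k-2)\,\mu_{k-2,\lambda'}\big), \qquad \zeta_{1/2} = \mu_{1,1/2}. \]
By Theorem~\ref{thm:link} we have $\zeta_\lambda(\tau_h) = h^\sharp(\lambda)$. Moreover, for $\lambda \leq 1/2$ the function $\zeta_\lambda$ is $(1/\lambda)$-Lipschitz for $\dbar$.

Set $h_\varphi(\lambda) = \zeta_\lambda(\varphi)$; the formula in (2) forces this choice. Let $h_m$ be the functions provided by Proposition~\ref{prop:approx}. Then $h_m^\sharp \to h_\varphi$ uniformly on compact subsets of $(0,1)$, so $h_\varphi$ is continuous. Passing to the limit in $\mu_{k,\lambda}(\tau_{h_m}) = \frac1k\sum_j h_m^\sharp(t_j)$ proves (2).

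For (3), if $\dbar(\varphi,\psi) = 0$, then $h_\varphi = h_\psi$ because each $\zeta_\lambda$ is Lipschitz. Conversely, suppose that $h_\varphi = h_\psi$. Fix $m$, let $h_m$ and $\tilde h_m$ be the approximations to $\varphi$ and $\psi$, and set
\[ v = (h_m - \tilde h_m)^\sharp, \qquad \epsilon = (C_\varphi+C_\psi)m^{-1/8}. \]
Lemma~\ref{lem:sikorav} gives $\dbar(\varphi,\psi) \leq \epsilon + |v|_*$, and our hypothesis gives $|v(\lambda)| \leq \epsilon/\lambda$ on $(0,1/2]$. The function $v$ is affine on $[0,\frac{1}{2m}]$, so its values at $\frac{1}{4m}$ and $\frac{1}{2m}$ bound it there by $10m\epsilon$. Altogether,
\[ |v(1-\lambda)| = |v(\lambda)| \leq 10\epsilon\min(m,1/\lambda) \quad \text{for } 0 \leq \lambda \leq 1/2. \]

Let $J = \lceil\log_2 m\rceil$. Cover $[0,1]$ by the interval $[0,2^{-J})$, the intervals $(2^{-j-2},2^{-j})$ for $1 \leq j<J$, the mirror images of all of these, and $(1/4,3/4)$. A subordinate partition of unity splits $v$ into $2J+1$ pieces. By Lemma~\ref{lem:sikorav}, each piece has $|\cdot|_* \leq 160\epsilon$. Hence $\dbar(\varphi,\psi) = O(m^{-1/8}\log m)$, and we let $m$ tend to infinity.
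\end{proof}

\subsection{Random orbits.}
For $X = (x_1,\dots,x_m) \in \bC^m$, write $\delta(X)$ for the value of $\delta$ on the measure $\nu_X$ that gives mass $1/m$ to each $x_i$. The following standard estimate is far from sharp, but it suffices.

\begin{lem}\label{lem:random}
There is an absolute constant $C_0$ such that $\int \delta(X)^{2/3}\,d\omega^{\otimes m}(X) \leq C_0m^{-1/8}$.
\end{lem}

\begin{proof}
Let $\eta = m^{-1/5}$. Cover $\{|x| \leq \eta^{-1/2}\}$ by $q = O(\eta^{-3})$ disjoint squares $S$ of side $\eta$. The rest $Z$ of the plane has $\omega(Z) \leq \eta$. Replacing a test function on each square by its value at the center shows that
\[ \delta(X) \leq 2\eta + \nu_X(Z) + \omega(Z) + \sum_S |\nu_X(S) - \omega(S)|. \]
The variable $\nu_X(S)$ has mean $\omega(S)$ and variance at most $\omega(S)/m$. By the Cauchy--Schwarz inequality, the last sum has mean at most $\sqrt{q/m} = O(\eta)$. So $\delta(X)$ has mean $O(m^{-1/5})$, and Jensen's inequality shows that $\delta(X)^{2/3}$ has mean $O(m^{-2/15})$.
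\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
Take $H_t$ as in Lemma~\ref{lem:fixed}, write $\varphi_t$ for its flow, and take the fixed point of the flow to be $\infty$.

Suppose that a function $G$ on $S^2$ has a critical point at $\infty$. Then its Hamiltonian vector field $V$ is Lipschitz on $\bC$, with constant at most an absolute multiple of $\|G\|_{C^2}$. Indeed, near $\infty$ we have $V(x) = -x^2\,\widetilde V(1/x)$, where $\widetilde V$ is the same field in the opposite chart and $\widetilde V(0) = 0$. The derivative of this expression is bounded by a multiple of the $C^1$ norm of $\widetilde V$.

\emph{Choosing the points.} Fix $m$. Each $\varphi_t$ preserves $\omega^{\otimes m}$. By Lemma~\ref{lem:random}, Birkhoff's ergodic theorem, and Poincar\'e recurrence, there is a tuple $X$ of distinct points of $\bC$ such that
\begin{equation}\label{eq:birkhoff}
\lim_{n\to\infty}\frac1n\int_0^n\delta(\varphi_tX)^{2/3}\,dt \leq C_0m^{-1/8}
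\end{equation}
and such that $\varphi^nX \to X$ along some sequence of integers $n \to \infty$. From now on $n$ is a large member of this sequence. The constants implicit in $O(1)$ and $o(n)$ may depend on $X$.

\emph{Closing up the orbits.} Keep $H_t$ for $0 \leq t \leq n$. For $n<t \leq n+1$, replace it by a Hamiltonian that is supported near $X$, has $C^2$ norm at most $1$, and moves each $\varphi^n(x_i)$ back to $x_i$. Let $x_i(t)$ be the resulting closed trajectories, and let $\Psi^0$ be the time $n+1$ map. It is the composite of $\varphi^n$ with a map whose derivative is bounded independently of $n$.

Each curve of $\cP$ has a collar in $S^2 \setminus X$ foliated by parallel copies of it. By the coarea formula, any smooth curve meets one of these copies at most a fixed multiple of its length many times. So Theorem~\ref{thm:yomdin} and the hypothesis $\ent(\varphi) = 0$ give
\begin{equation}\label{eq:complexity}
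\log\big(2+i(\cP,\Psi^0\cP)\big) \leq \log\big(2+\len(\varphi^n\cP)\big) + O(1) = o(n).
\end{equation}

\emph{Making the map trivial near the points.} Let $A_{i,t}$ be the restriction to $S^2$ of the affine function on $\bR^3$ that has the same $1$-jet as $H_t$ at $x_i(t)$ and whose gradient is tangent to the sphere there. Let $\chi$ be a cutoff function that equals $1$ on $[0,2]$ and $0$ on $[3,\infty)$. Given $n$, we take $r$ so small that the discs of radius $3r$ about the $x_i(t)$ are disjoint and avoid $\infty$ at all times. For $0 \leq t \leq n+1$, set
\[ H^r_t = H_t + \sum_i \chi\big(\mathrm{dist}(\cdot,x_i(t))/r\big)\,(A_{i,t} - H_t). \]
Since $A_{i,t} - H_t$ vanishes to second order at $x_i(t)$, we have $H^r_t - H_t = O(r^2)$, and $\|H^r_t\|_{C^2}$ is at most an absolute multiple of $\|H_t\|_{C^2}$.

Affine functions generate rotations. So the new flow carries $B_i(2r)$ isometrically along $x_i(t)$, and at time $n+1$ it acts on this disc as a rotation by an angle in $[-\pi,\pi]$. During $n+1<t \leq n+2$ we undo these rotations, using the rotation Hamiltonians that vanish at the $x_i$, cut off by $\chi$ in the same way. Their $C^2$ norms are absolutely bounded.

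Write $\psi_t$ for the whole isotopy, and set $\Psi = \psi_{n+2}$. It has the following properties:
\begin{itemize}
\item $\Psi$ is the identity on each $B_i(2r)$.
\item $\Psi$ is isotopic to $\Psi^0$ relative to $X$, because interpolating linearly between the Hamiltonians does not change the trajectories $x_i(t)$. Hence \eqref{eq:complexity} also holds for $\Psi$.
\item $d(\Psi,\varphi^n) = O(1)$, provided that $nr^2 \leq 1$.
\item $\psi_t$ fixes $\infty$, and its vector fields are $\Lambda$-Lipschitz on $\bC$ for a constant $\Lambda$ that depends only on the original Hamiltonian. In particular, $\Lambda$ is independent of $m$, $X$, $n$, and $r$.
\end{itemize}

\emph{Moving the area.} Let $\sigma$ be a smooth non-negative $2$-form of integral $1$ with mass $1/m$ in each $B_i(r)$. For fixed $n$, as $r \to 0$ we have $\delta((\psi_t)_*\sigma) \to \delta(\varphi_tX)$ uniformly for $0 \leq t \leq n$. If $r$ is small enough in terms of $n$, then Lemma~\ref{lem:winding} and \eqref{eq:birkhoff} bound the action difference of $\Psi$ by
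\[ \osc F \leq 2\Lambda C_0m^{-1/8}\,n + o(n). \]
Proposition~\ref{prop:discs} and \eqref{eq:complexity} now give
\[ d(\varphi^n,\cT_m) \leq d(\Psi,\cT_m) + O(1) \leq 2\Lambda C_0m^{-1/8}\,n + o(n). \]
So for some $n$ and some $\tau_h \in \cT_m$ we have $d(\varphi^n,\tau_h) \leq 3\Lambda C_0m^{-1/8}n$. Since $\tau_h = \tau_{h/n}^n$ and $\tau_{h/n} \in \cT_m$, the description of $\dbar$ as an infimum gives $\dbar(\varphi,\tau_{h/n}) \leq 3\Lambda C_0m^{-1/8}$. We take $C_\varphi = 3\Lambda C_0$.
\end{proof}

\end{document}
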